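# Maximum likelihood for Gibbs point processes at a phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the maximum likelihood estimator of a stationary Gibbs point process when the true parameter may lie on a phase transition. For finite range exponential families with finite Fisher information, the estimator converges at the standard rate, and each of its limit laws is a projection of the efficient Gaussian law onto a convex set. In the plane, local asymptotic normality and asymptotic normality fail at every first-order transition. For the area-interaction process at phase coexistence and large activity, we identify the limit. It is Gaussian in dimension three or more. In dimension two it is a censored Gaussian law, whose threshold is determined by the surface tension and the Cheeger constant of the observation window.

## 1. Introduction

Gibbs point processes are the standard models for point patterns with interaction, and the maximum likelihood estimator (MLE) is the benchmark for their other estimators. Its theory nevertheless lags behind theirs. Coeurjolly, Dereudre, Drouilhet and Lavancier [7] proved that Takacs-Fiksel estimators of finite range models are asymptotically normal whether or not a phase transition occurs. They noted the lack of such results for the MLE, and hoped that local asymptotic normality (LAN) would hold for most Gibbs models. We determine what happens to the likelihood at a phase transition.

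The asymptotic normality of the MLE is due to Mase [21] for sparse patterns and to Jensen [18] under Dobrushin's condition; see [14], [17] for lattice fields. Recent limit theorems and mixing estimates [15], [16] also concern regimes where the Gibbs measure is unique. Dereudre and Lavancier [10] proved consistency without this restriction. The limit law remained open, with the suggestion that a phase transition might change the rate or produce a non-Gaussian limit [9, Section 3.1]. The closest result is for a mean field model: Comets and Gidas [8] found that the MLE of the Curie-Weiss field is superefficient at the first-order transition. We know of no limit law for the MLE of a Gibbs point process at phase coexistence.

We consider the likelihood conditional on the points near the edge of the window. If the Fisher information per unit volume is finite, there is only one way in which the classical theory can fail: the Gaussian limit is projected onto a convex set (Theorem 2). No mixing or uniqueness is assumed. In the plane, the classical theory does fail at every first-order transition (Theorem 3). This applies, for instance, to the transitions of [11] whenever the model is of the type considered below. Our main result, Theorem 4, gives the exact limit for the area-interaction process. In the plane, the limit law has an atom whose mass tends to $1/2$ as the activity grows, and it depends on the shape of the window.

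The role of the dimension has a simple explanation. In a window of diameter $n$, a change of parameter of the size of the statistical error rewards a macroscopic droplet of the other phase by an amount of order $n^{d/2}$. The boundary of the droplet costs an amount of order $n^{d-1}$. These two orders agree exactly when $d=2$.

Several ideas come from elsewhere. The competition between an Ising boundary condition and a field of order $1/n$ was analysed by Schonmann and Shlosman [25]. Our droplet estimate follows the $L^1$ approach to the Wulff construction [5]. The mixing estimate combines the exchange argument of [4] with the ratio mixing of [1]. The central limit theorem uses conditional centering as in [19] and a block variance argument in the manner of [22]. The use of epi-convergence for estimators follows [13].

Section 2 sets out the notation and the models. Section 3 presents the estimator and the area-interaction process. The results are stated and discussed in Section 4 and proved in Section 5.

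## 2. Background and notation

### 2.1 General notation

We write $|A|$ for the volume or the cardinality of $A$, $A^{+r}$ for its closed $r$-neighbourhood and $\mathrm{Per}\,A$ for its perimeter. A *continuum* is a compact connected set. A configuration $\varphi$ is a locally finite subset of $\mathbb R^d$, and $\varphi_\Lambda=\varphi\cap\Lambda$. In Theorems 2 and 3 the points may carry marks, which we omit from the notation. The Poisson process of intensity $z$ on $\Lambda$ is denoted by $\pi^z_\Lambda$. Constants $c,C>0$ do not depend on $n$ and may change from line to line.

The windows are $\Lambda_n=nW$, where $W$ is compact and convex with non-empty interior.

### 2.2 Gibbs point processes

Let $H_0$ and $\mathbf H$ be translation invariant measurable functions of finite configurations, with values in $\mathbb R\cup\{+\infty\}$ and $\mathbb R^p$, which vanish at $\emptyset$. The function $H_0$ may encode a hard core. We assume that it is hereditary, and we only consider configurations whose finite subsets have finite $H_0$. Let $V_0(x|\varphi)$ and $\mathbf V(x|\varphi)$ be the increments of $H_0$ and $\mathbf H$ when $x$ is added to $\varphi$. The local energy is
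$$V(x|\varphi;\theta)=V_0(x|\varphi)+\theta\cdot\mathbf V(x|\varphi).$$

Inserting the points of $\varphi_\Lambda$ one by one into $\varphi_{\Lambda^c}$, and summing the increments, defines $V_{0,\Lambda}(\varphi)$ and $\mathbf V_\Lambda(\varphi)$. A Gibbs measure with parameter $\theta$ is a law under which, for every bounded $\Lambda$, the conditional density of $\varphi_\Lambda$ given $\varphi_{\Lambda^c}$ with respect to $\pi^1_\Lambda$ is
$$f_\Lambda(\varphi;\theta)=Z_\Lambda(\varphi_{\Lambda^c};\theta)^{-1}\exp\big(-V_{0,\Lambda}(\varphi)-\theta\cdot\mathbf V_\Lambda(\varphi)\big).$$

**[Mod]** The set $\Theta\subset\mathbb R^p$ is compact and convex. The increments depend only on $\varphi_{B(x,R)}$ for some $R$. For some $C$ and $k$, and all $\theta\in\Theta$,
$$V(x|\varphi;\theta)\ge -C,\qquad \|\mathbf V(x|\varphi)\|\le C(1+|\varphi_{B(x,R)}|)^k .$$
The observed process $\Phi$ has a stationary ergodic Gibbs law $P$, whose parameter $\theta^\star$ is interior to $\Theta$.

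**[Ident]** There is no $u\ne0$ such that $u\cdot\mathbf V(0|\Phi)=0$ almost surely on $\{V_0(0|\Phi)<\infty\}$.

This is essentially the class **[Exp]** of [7], with hard cores allowed. All the conditional laws are dominated by one Poisson process [12], so $\mathbf V_\Lambda(\Phi)$ has moments of all orders. Inserting the points in lexicographic order and applying the ergodic theorem shows that
$$|\Lambda_n|^{-1}\mathbf V_{\Lambda_n}(\Phi)\to m(P)\quad\text{in }L^1$$
for a deterministic vector $m(P)$. There is a *first-order transition* at $\theta^\star$ if two stationary ergodic Gibbs measures with this parameter have different values of $m$.

## 3. The likelihood procedure

### 3.1 Presentation

We observe $\Phi$ in $\Lambda_n^{+R}$. The MLE $\widehat\theta_n$ is any measurable maximiser of $f_{\Lambda_n}(\Phi;\cdot)$ over $\Theta$, and we put
$$\widehat u_n=|\Lambda_n|^{1/2}(\widehat\theta_n-\theta^\star).$$

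The score and the Fisher information in $\Lambda$ are
$$\mathbf S_\Lambda=\mathbf E(\mathbf V_\Lambda|\Phi_{\Lambda^c})-\mathbf V_\Lambda,\qquad \mathcal I_\Lambda=\mathbf E(\mathbf S_\Lambda\mathbf S_\Lambda^T).$$
Let $\mathcal F_n=\sigma(\Phi_{\Lambda_n^c})$ and $S_n=|\Lambda_n|^{-1/2}\mathbf S_{\Lambda_n}$. The log-likelihood ratio of $\theta^\star+|\Lambda_n|^{-1/2}u$ against $\theta^\star$ is
$$\mathcal L_n(u)=u\cdot S_n-\psi_n(u),\qquad \psi_n(u)=\log\mathbf E(e^{u\cdot S_n}|\mathcal F_n)\ge0 .$$
We set $\psi_n(u)=+\infty$ when this parameter is outside $\Theta$.

**Lemma 1.** *Under **[Mod]** and **[Ident]**, for each $u\neq0$, $|\Lambda_n|^{-1}u^T\mathcal I_{\Lambda_n}u$ converges to a limit in $(0,+\infty]$ which does not depend on $W$.*

**[Inf]** This limit is finite for every $u$.

The limit is then $u^T\mathcal Iu$ for a positive definite matrix $\mathcal I$. Assumption **[Inf]** holds whenever the variance of $\mathbf V_{\Lambda_n}$ is $O(|\Lambda_n|)$. We put
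$$\|u\|_{\mathcal I}^2=u^T\mathcal Iu,\qquad q(u)=\tfrac12\|u\|_{\mathcal I}^2,$$
and we write $\Pi_K$ for the projection onto a closed convex set $K$ in this norm. The vector $\mathbf G$ has law $\mathcal N(0,\mathcal I^{-1})$. The LAN property means that $S_n$ converges in law to $\mathcal N(0,\mathcal I)$ and that $\psi_n(u)\to q(u)$ in probability for every $u$.

### 3.2 The area-interaction process

For the area-interaction process [3], we have $H_0=0$ and
$$\mathbf H(\varphi)=(|\varphi|,|U(\varphi)|),\qquad U(\varphi)=\bigcup_{x\in\varphi}B(x,1).$$
Two phases coexist at $\theta^\star=(-\log z,z)$ when $d\ge 2$ and $z$ is large [24], [6]. We recall their random cluster construction.

Attach to each point of a configuration $\eta$ an open ball of radius $1/2$, called its *grain*. The *clusters* are the groups of points connected by overlapping grains. A set is *vacant* if it meets no grain. For bounded $\Delta$, let
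$$\mathbb Q_\Delta(d\eta)\propto 2^{k_\Delta(\eta)}\pi^z_\Delta(d\eta),$$
where $k_\Delta$ counts the clusters with no point within distance $1$ of $\Delta^c$. For large $z$, these measures converge to an isometry invariant measure $\mathbb Q$ as $\Delta\uparrow\mathbb R^d$ (Section 5.4).

Give each point an independent fair coin, and give each finite cluster the coin of its lexicographically first point. Let $\Phi^-$ consist of the finite clusters showing heads, and let $\Phi^+$ consist of $\Phi^-$ and the infinite clusters. Their laws $P^-$ and $P^+$ are the gas and liquid phases. The coordinates of $m(P^\pm)$ are the intensity and the covered volume fraction.

In the plane, let $a(r)$ be the $\mathbb Q$-probability that a vacant continuum of diameter at least $r$ meets $B(0,1)$. The *surface tension* and the *Cheeger constant* of the window are
$$\tau=\liminf_{r\to\infty}-\frac{\log a(r)}r,\qquad \mathrm{ch}(W)=\inf_{A\subset W}\frac{\mathrm{Per}\,A}{|A|}.$$
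The last infimum is attained at a convex set [20]. The scale-free quantity $\mathrm{ch}(W)|W|^{1/2}$ equals $2+\sqrt\pi$ for a square and $2\sqrt\pi$ for a disc.

## 4. Asymptotic results

### 4.1 The possible limit laws

**Theorem 2.** *Assume **[Mod]** and **[Ident]**.*

*(i) Under **[Inf]**, every subsequence has a further subsequence along which*
$$\big(\widehat u_n,\;2\mathcal L_n(\widehat u_n)\big)\xrightarrow{d}\big(\Pi_K\mathbf G,\;\|\mathbf G\|_{\mathcal I}^2-\|\mathbf G-\Pi_K\mathbf G\|_{\mathcal I}^2\big),$$
*where $K$ is a random closed convex set which contains $0$ and is independent of $\mathbf G$.*

*(ii) Under **[Inf]**, LAN holds if and only if $\widehat u_n\xrightarrow{d}\mathbf G$.*

*(iii) If $p=1$ and **[Inf]** fails, then $\widehat u_n\to0$ in probability.*

In a one-parameter family, the MLE therefore converges at least at the rate $|\Lambda_n|^{1/2}$, at every interior parameter and in every ergodic phase. Part (i) also shows that the usual $\chi^2_p$ likelihood ratio regions keep at least their nominal asymptotic coverage.

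### 4.2 First-order transitions

**Theorem 3.** *Let $d=2$ and assume **[Mod]**. Suppose that another stationary ergodic Gibbs measure $P'$ with parameter $\theta^\star$ satisfies $\delta:=m(P)-m(P')\ne0$. Then there is $\kappa_0<\infty$ such that $\mathcal L_n\to-\infty$ in probability, uniformly on compact subsets of $\{u:u\cdot\delta>\kappa_0\}$.*

*Consequently LAN fails, and every limit law of $\widehat u_n$ is carried by $\{u:u\cdot\delta\le\kappa_0\}$. In particular, no subsequence has a non-singular Gaussian limit.*

**Theorem 4.** *Let $d\ge2$. There is $z_0(d)$ such that the following holds for the area-interaction process at $\theta^\star=(-\log z,z)$, $z\ge z_0$, in either phase $P=P^\sigma$, $\sigma=\pm$. Assumptions **[Mod]**, **[Ident]** and **[Inf]** are satisfied for any compact convex neighbourhood $\Theta$ of $\theta^\star$, and $\delta:=m(P^\sigma)-m(P^{-\sigma})\neq0$.*

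*(i) If $d\ge3$, LAN holds and $\widehat u_n\xrightarrow{d}\mathcal N(0,\mathcal I^{-1})$.*

*(ii) If $d=2$, then $0<\tau\le2z$. With*
$$\kappa=\tau\,\mathrm{ch}(W)\,|W|^{1/2},\qquad s^2=\delta^T\mathcal I^{-1}\delta,$$
*we have*
$$|\Lambda_n|^{1/2}(\widehat\theta_n-\theta^\star)\xrightarrow{d}\mathbf G-\frac{(\delta\cdot\mathbf G-\kappa)_+}{s^2}\,\mathcal I^{-1}\delta .$$
*In particular, $\delta\cdot\widehat u_n$ converges in law to $\min(sN,\kappa)$, where $N$ is standard normal.*

*(iii) The mass of the atom of this law at $\kappa$ tends to $1/2$ as $z\to\infty$.*

### 4.3 Discussion

**Remark 1.** Under **[Inf]**, the MLE is asymptotically at least as accurate as the Takacs-Fiksel estimators. Take test functions $\mathbf h$ for which the central limit theorem of [7] applies and condition **[H]** of that paper holds. Let $\mathbf C_\Lambda$ be the vector of their innovations, $\Sigma$ its asymptotic covariance, and $\mathcal E=\mathbf E(\mathbf V\mathbf h^Te^{-V})$ the sensitivity matrix, assumed to have rank $p$.

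The Georgii-Nguyen-Zessin (GNZ) formula gives $\mathbf E(\mathbf S_\Lambda\mathbf C_\Lambda^T)=|\Lambda|\mathcal E$. Hence $\Sigma\ge\mathcal E^T\mathcal I^{-1}\mathcal E$, and the asymptotic covariance $(\mathcal E\mathcal E^T)^{-1}\mathcal E\Sigma\mathcal E^T(\mathcal E\mathcal E^T)^{-1}$ of the estimator is at least $\mathcal I^{-1}$. On the other hand $\|\Pi_K\mathbf G\|_{\mathcal I}\le\|\mathbf G\|_{\mathcal I}$, with strict inequality when $\mathbf G\notin K$. In Theorem 4(ii) the MLE is thus superefficient, while Takacs-Fiksel estimators remain Gaussian.

**Remark 2.** Some cases are not settled here. Theorem 2 does not cover infinite information when $p\ge2$, which is expected at critical points. Theorem 4 requires large $z$. The likelihood with free boundary condition, considered in [10], has an edge bias and is not treated.

## 5. Proofs of the asymptotic results

### 5.1 Proof of Lemma 1

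Let $B_1,\dots,B_k\subset\Lambda$ be at mutual distances greater than $R$, and let $\mathcal G$ be generated by the points outside their union. Then $\mathbf V_\Lambda-\sum_j\mathbf V_{B_j}$ is $\mathcal G$-measurable. Given $\mathcal G$, the $\Phi_{B_j}$ are independent with densities $f_{B_j}$. Hence
$$\mathbf S_\Lambda=\sum_j\mathbf S_{B_j}+\mathbf E(\mathbf S_\Lambda|\mathcal G),\tag{1}$$
and the terms on the right are uncorrelated. In particular, $i(\Lambda):=u^T\mathcal I_\Lambda u$ satisfies $i(\Lambda)\ge\sum_ji(B_j)$.

Put $Q_L=[0,L]^d$ and $i^*=\sup_Li(Q_L)/(L+R)^d$. Packing $\Lambda_n$ with translates of $Q_L$, at any spacing $b>L+R$, gives $\liminf i(\Lambda_n)/|\Lambda_n|\ge i^*$. In particular $i(Q_L)/L^d\to i^*$.

Suppose that $i^*<\infty$. Place $\Lambda_n$ in a cube $Q$ of side $Cn$ and pack the rest of $Q$ in the same way. Then
$$i(Q)\ge i(\Lambda_n)+\big(|Q|-|\Lambda_n|-o(n^d)\big)\,b^{-d}\,i(Q_L).$$
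Letting $n$, then $L$, tend to infinity gives $\limsup i(\Lambda_n)/|\Lambda_n|\le i^*$.

Finally, suppose that $i(Q_1)=0$. Then $u\cdot\mathbf V_{Q_1}$ is conditionally constant. It vanishes almost surely, since $Q_1$ is empty with positive conditional probability. By the GNZ formula, $u\cdot\mathbf V_{Q_1}(\Phi\cup x)=0$ for almost every $x\in Q_1$ with $V_0(x|\Phi)<\infty$. Taking the difference contradicts **[Ident]**. Thus $i^*>0$. ∎

### 5.2 Proof of Theorem 2

*Step 1. Under **[Inf]**, the conditional law $\mu_n$ of $S_n$ given $\mathcal F_n$ converges weakly, in probability, to $\mathcal N(0,\mathcal I)$.*

Apply (1) to the cubes $B_j=Q_L+bj$, $j\in\mathbb Z^d$, contained in $\Lambda_n$. Let $\Sigma_j=\mathbf E(\mathbf S_{B_j}\mathbf S_{B_j}^T|\mathcal G)$. These matrices are translates of one square integrable function of $\Phi$. The spectral measures of its centered entries have countably many atoms, and none at $0$ by ergodicity. For all but countably many $b$, they therefore give no mass to $2\pi b^{-1}\mathbb Z^d$. For such $b$, the mean ergodic theorem gives
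$$|\Lambda_n|^{-1}\sum_j\Sigma_j\to b^{-d}\mathcal I_{Q_L}\quad\text{in }L^2.\tag{2}$$

Given $\mathcal G$, the vector $X_n=|\Lambda_n|^{-1/2}\sum_j\mathbf S_{B_j}$ is a sum of independent centered vectors. The sum of their third absolute moments tends to $0$ in $L^1$. By Lyapunov's theorem,
$$\mathbf E(e^{iv\cdot X_n}|\mathcal G)\to\exp\big(-\tfrac12b^{-d}v^T\mathcal I_{Q_L}v\big)\quad\text{in }L^1.$$
The same holds given $\mathcal F_n\subset\mathcal G$. By (1),
$$\mathbf E\|S_n-X_n\|^2\to\mathrm{Tr}(\mathcal I-b^{-d}\mathcal I_{Q_L}).$$
This is arbitrarily small for $L$ large and $b$ close to $L+R$, which proves the claim.

*Step 2. The limits of $\psi_n$.*

Functions $g_n$ *epi-converge* to $g$ if $\liminf g_n(u_n)\ge g(u)$ whenever $u_n\to u$, and if $g_n(u_n)\to g(u)$ for at least one such sequence. We use the following facts [23, Chapter 7]. Epi-convergence makes the extended real lower semicontinuous functions on $\mathbb R^p$ a compact metrizable space. If the $g_n$ are convex, so is $g$, and the convergence is locally uniform when $g$ is finite. For convex $g_n$, minima and minimisers converge when $g$ is proper and coercive with a unique minimiser.

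Pass to a subsequence along which $(\psi_n,\mu_n,S_n)$ converges in law to $(g,\mathcal N(0,\mathcal I),S)$. Since $\psi_n$ is $\mathcal F_n$-measurable, Step 1 shows that $S$ has law $\mathcal N(0,\mathcal I)$ and is independent of $g$. By Skorokhod's theorem we may assume that the convergence is almost sure.

Fatou's lemma gives $g\ge q$. Suppose that $g(u)<\infty$, and choose $u_n\to u$ with $\psi_n(u_n)$ bounded. For $0<\lambda<1$, the functions $x\mapsto e^{\lambda u_n\cdot x}$ are bounded in $L^{1/\lambda}(\mu_n)$, hence uniformly integrable. Thus $\psi_n(\lambda u_n)\to q(\lambda u)$, and $g(\lambda u)\le q(\lambda u)$. Lower semicontinuity then gives $g(u)=q(u)$.

It follows that $g=q$ on $K=\{g\le q\}$ and $g=+\infty$ elsewhere. The set $K$ is closed and convex, and it contains $0$ because $\psi_n(0)=0$. The definition of epi-convergence also gives two criteria for later use:

- **(a)** If $\psi_n(u)$ is tight, then $u\in K$ almost surely.
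- **(b)** If $O$ is open and $\inf_O\psi_n\to\infty$ in probability, then $K\cap O=\emptyset$ almost surely.

*Step 3. Proof of (i) and (ii).*

The convex functions $-\mathcal L_n$ epi-converge to $u\mapsto g(u)-u\cdot S$. Its unique minimiser is $\Pi_K\mathbf G$, where $\mathbf G=\mathcal I^{-1}S$. Convergence of minimisers and minima gives (i).

Under LAN, criterion (a) gives $K=\mathbb R^p$, so $\widehat u_n\xrightarrow{d}\mathbf G$. Conversely, suppose that $\widehat u_n\xrightarrow{d}\mathbf G$. Since $0\in K$,
$$\|\Pi_K\mathbf G\|_{\mathcal I}^2+\|\mathbf G-\Pi_K\mathbf G\|_{\mathcal I}^2\le\|\mathbf G\|_{\mathcal I}^2 .$$
Taking expectations shows that $\mathbf G\in K$ almost surely, so $K=\mathbb R^p$ by independence. Thus $g=q$ along every subsequence, and LAN holds.

*Step 4. Proof of (iii).*

Fix $u\neq0$. Put $t=|\Lambda_n|^{-1/2}u$ and $\chi_j(t)=\log\mathbf E(e^{t\mathbf S_{B_j}}|\mathcal G)$. By (1),
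$$e^{\mathcal L_n(u)}=M\prod_je^{t\mathbf S_{B_j}-\chi_j(t)},$$
where $M$ is $\mathcal G$-measurable with mean $1$. Conditioning on $\mathcal G$ and applying the Cauchy-Schwarz inequality gives
$$\big(\mathbf Ee^{\mathcal L_n(u)/2}\big)^2\le\mathbf E\exp\sum_j\big(2\chi_j(t/2)-\chi_j(t)\big).$$

Each summand is non-positive. It equals $-t^2\Sigma_j/4$ up to a remainder which is $O(|t|^3)$ in $L^1$, by Poisson domination. The convergence (2) did not use **[Inf]**, so the right side tends to $\exp(-u^2b^{-d}\mathcal I_{Q_L}/4)$. This is arbitrarily small when **[Inf]** fails. Hence $\mathcal L_n(u)\to-\infty$ in probability for each $u\ne0$, and concavity gives $\widehat u_n\to0$. ∎

### 5.3 Proof of Theorem 3

Let $\Lambda^-$ consist of the points of $\Lambda=\Lambda_n$ at distance greater than $R$ from $\Lambda^c$. Requiring $\Lambda\setminus\Lambda^-$ to be empty gives a lower bound on $Z_\Lambda$. Inserting the points of this layer last, each with energy at least $-C$, gives an upper bound. Since the layer has area $O(n)$,
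$$\big|\log Z_\Lambda(\varphi_{\Lambda^c};\theta)-\log Z_{\Lambda^-}(\emptyset;\theta)\big|\le Cn$$
for all $\varphi$ and all $\theta\in\Theta$.

Let $t=|\Lambda|^{-1/2}u$, and let $\mathbf E'$ denote expectation under $P'$. For any two boundary conditions $\varphi$ and $\varphi'$, this bound and Jensen's inequality give
$$\log\frac{Z_\Lambda(\varphi_{\Lambda^c};\theta^\star+t)}{Z_\Lambda(\varphi_{\Lambda^c};\theta^\star)}\ge-t\cdot\mathbf E'(\mathbf V_\Lambda|\varphi'_{\Lambda^c})-4Cn .$$
Averaging over $\varphi'$ with law $P'$, we obtain
$$\mathcal L_n(u)\le-t\cdot\big(\mathbf V_\Lambda(\Phi)-\mathbf E'\mathbf V_\Lambda\big)+4Cn=-|\Lambda|^{1/2}\big(u\cdot\delta-\kappa_0+\|u\|\,o_P(1)\big),$$
where $\kappa_0=4C|W|^{-1/2}$. The remaining assertions follow from $\mathcal L_n(\widehat u_n)\ge0$. ∎

### 5.4 Estimates for the random cluster measure

Cut $\mathbb R^d$ into closed cubes of side $1/(3d)$, called *cells*. Two cubes of a grid are *adjacent* if they intersect. Points in adjacent cells belong to the same cluster, and a cell containing a vacant point is empty.

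Adding a point multiplies $2^{k_\Delta}$ by a factor between $2^{-3^d}$ and $2$. Hence, for $A\subset\Delta$,
$$e^{-2z|A|}\le\mathbb Q_\Delta(\eta_A=\emptyset\,|\,\eta_{A^c})\le e^{-cz|A|},\tag{3}$$
and $\eta_A$ is conditionally dominated by $\pi_A^{2z}$ [12]. In Lemmas 5 and 6, $z\ge z_0(d)$ and the constants depend only on $d$, except that the convergence in Lemma 6(ii) is for fixed $W$.

We use the classical fact that a continuum in $\mathbb R^d$, $d\ge2$, with its holes filled in has a connected boundary.

**Lemma 5.** *Let $A$ be bounded and convex, let $r\ge r_0(d)$, and assume that $A^{+r}\subset\Delta\cap\Delta'$. If the event $E$ depends on $\eta_A$ and the event $F$ depends on the points outside $A^{+r}$, then each of the numbers*
$$\mathbb Q_\Delta(E\cap F)\qquad\text{and}\qquad\mathbb Q_{\Delta'}(E)\,\mathbb Q_\Delta(F)$$
*is at least $1-|A^{+r}|e^{-r}$ times the other.*

*Proof.* Let $(\eta,\eta')$ have law $\mathbb Q_\Delta\otimes\mathbb Q_{\Delta'}$. Group the cells into boxes of side $2$. A box is *full* if each of its cells contains a point of $\eta$ and a point of $\eta'$. A box is *spoiled* if it, or an adjacent box, meets $A$ or is not full.

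Let $O$ be the connected component of the spoiled boxes which contains $A$, with its holes filled in. Let $\mathcal S$ be the event $O\subset A^{+r/2}$. By convexity, filling the holes does not affect this event.

If $\mathcal S$ fails, there is a path of $\lfloor cr\rfloor$ distinct spoiled boxes such that they and their neighbours lie in $A^{+r}\setminus A$. There are thus at least $c'r$ distinct non-full boxes along the path. There are at most $|A^{+r}|C^r$ ways to choose the path, these boxes, and an empty cell of $\eta$ or $\eta'$ in each. By (3), each choice has conditional probability at most $e^{-c''zr}$, given both configurations outside $A^{+r}\setminus A$. For large $z$, the conditional probability that $\mathcal S$ fails is therefore at most $|A^{+r}|e^{-r}$.

On $\mathcal S$, exchange $\eta_O$ and $\eta'_O$. This does not change the full boxes, so it is an involution. It preserves the product Poisson measure.

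The boxes touching $\partial O$ are full, and their union is connected. All their points thus lie in one cluster, before and after the exchange. This layer extends to distance $2$ on both sides of $\partial O$. Consequently $k_\Delta(\eta)$ is the number of other clusters inside $O$, which depends only on $\eta_O$, plus a function of $\eta_{O^c}$. The same holds for $\eta'$. The exchange therefore preserves $k_\Delta(\eta)+k_{\Delta'}(\eta')$, and hence the law of the pair on $\mathcal S$.

It maps $\{\eta\in E\cap F\}\cap\mathcal S$ onto $\{\eta'\in E,\ \eta\in F\}\cap\mathcal S$. Together with the conditional bound on $\mathcal S$, this proves the lemma. ∎

Lemma 5 shows that $\mathbb Q_\Delta$ converges locally in total variation, to a limit $\mathbb Q$ which does not depend on how $\Delta\uparrow\mathbb R^d$. The limit is therefore isometry invariant. It satisfies (3), the Poisson domination and Lemma 5. The lemma remains true when the independent coins are attached to the points. From now on, $\mathbb P$ is the joint law of $\eta$ and the coins.

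For a finite cluster $\gamma$, let $\widehat\gamma$ be the union of its closed grains with the holes filled in. The diameter of $\gamma$ means that of $\widehat\gamma$. The set $\partial\widehat\gamma$ is a vacant continuum of the same diameter, so the cells meeting it form a connected set of empty cells. We also have the following property.

**(T)** If a convex set contains points of two clusters, not both infinite, then it meets $\partial\widehat\gamma$ for a finite one $\gamma$ of the two.

Indeed, one of the two is a finite cluster $\gamma$ such that the other lies outside $\widehat\gamma$.

Put $\ell=\log^2n$, and call a set or a cluster *large* if its diameter is at least $\ell$. Let $\mathcal C_n$ be the union of the large connected components of empty cells whose distance to $\Lambda_n$ is at most $n$ plus their diameter. Let $N_n$ be its number of cells.

**Lemma 6.** *(i) The probability that a finite cluster of diameter at least $r\ge0$ has a point in a given unit ball is at most $Ce^{-cz-r}$.*

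*(ii) $\mathbf Ee^{N_n}\to1$. In particular, $\mathbb P(\mathcal C_n\ne\emptyset)\to0$.*

*Proof.* At most $C^k$ connected sets of $k$ cells contain a given cell. By (3), any $k$ given cells are empty with probability at most $e^{-czk}$. The probability in (i) is therefore at most $\sum_{k\ge r\vee1}Ck^dC^ke^{-czk}$. For (ii), summing over families of disjoint connected sets of cells gives
$$1\le\mathbf Ee^{N_n}\le\exp\Big(\sum_{k\ge\ell}C_W(n+k)^d(Ce^{1-cz})^k\Big)\to1.\qquad∎$$

Let $\Phi^{\pm,r}$ be defined as $\Phi^\pm$, but with all clusters of diameter at least $r$ treated as infinite. Its restriction to a set $A$ depends only on the points and coins in $A^{+r+1}$. By Lemma 6(i), it agrees with $\Phi^\pm$ in a unit ball except with probability $Ce^{-r}$. With Lemma 5, this shows that $P^\pm$ are mixing, hence ergodic.

These measures are Gibbs. Under $\mathbb Q_\Delta$, colour the boundary clusters $+$ and the other clusters by their coins. This gives two Poisson processes of intensity $z$, conditioned to stay at distance $1$ from each other, with no $-$ point near $\Delta^c$. Integrating out one colour gives the other the weight $e^{-z|U|}$ away from the boundary. The local approximation is uniform in $\Delta$ and the range is finite, so the Gibbs property passes to the limit.

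### 5.5 Proof of Theorem 4

Write $\Lambda=\Lambda_n$, $\Phi=\Phi^\sigma$ and $m^\pm=m(P^\pm)$. For a set $A$, put
$$\mathbf T_A(\varphi)=\big(|\varphi_{A\cap\Lambda}|,\ |U(\varphi)\cap A\cap\Lambda^{+1}|\big),\qquad\mathbf T=\mathbf T_{\mathbb R^d}.$$
The difference $\mathbf T(\Phi)-\mathbf V_\Lambda(\Phi)$ is $\mathcal F_n$-measurable. We may therefore use $\mathbf T$ to compute the score.

*Step 1. The assumptions.*

Assumption **[Mod]** is clear. Assumption **[Ident]** holds because the volume added by a point is not almost surely constant. By (3) and Lemma 6(i), a cell contains a point of an infinite cluster with positive probability, so $\delta\ne0$.

Let $A$ and $A'$ be subsets of two unit cubes at distance $r$. Approximate $\Phi^\pm$ by $\Phi^{\pm,r/4}$, and use Lemma 5 and Poisson domination. This gives
$$\big\|\mathrm{Cov}\big(\mathbf T_A(\Phi^\pm),\mathbf T_{A'}(\Phi^\pm)\big)\big\|\le Ce^{-cr}.\tag{4}$$
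Summing over unit cubes proves **[Inf]**.

In the plane, counting connected sets of empty cells gives $\tau>0$. Emptying the $1/2$-neighbourhood of a segment and using (3) gives $\tau\le2z$.

By Theorem 2, it remains to identify $K$. We show that $K=\mathbb R^2$ if $d\ge3$, and that $K=\{u:u\cdot\delta\le\kappa\}$ if $d=2$.

*Step 2. Reduction to the volume of the droplets.*

Fix $u\ne0$ and put
$$t=|\Lambda|^{-1/2}u,\qquad X=-t\cdot\big(\mathbf T(\Phi)-\mathbf E\mathbf T(\Phi)\big).$$
Jensen's inequality gives $\mathbf E\psi_n(u)\le\log\mathbf Ee^X$ for large $n$. By criterion (a), $u\in K$ as soon as $\mathbf Ee^X=O(1)$.

Let $w=\sqrt n$. The *blocks* are the cubes of a grid of side $w$ which meet $\Lambda^{+1}$. Their number is of order $w^d$, and $\|t\|$ is of order $w^{-d}$.

Let $\mathcal A$ be the event that every block contains at most $C_1w^d$ points of $\eta$. Poisson domination gives $\mathbf Ee^{2X}\le e^{Cw^d}$ and $\mathbb P(\mathcal A^c)\le Cw^de^{-(C_1-C)w^d}$. For $C_1$ large, the Cauchy-Schwarz inequality shows that $\mathbf E(e^X\mathbf 1_{\mathcal A^c})\to0$.

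For each block $Q$, define
$$\xi_Q^\pm=\big(\mathbf T_Q(\Phi^{\pm,\ell})-\mathbf E\mathbf T_Q(\Phi^\pm)\big)\mathbf 1\{|\eta_Q|\le C_1w^d\}.$$
This vector depends on the points and coins in $Q^{+\ell+2}$. By (4) and Lemma 6(i),
$$\|\xi^\pm_Q\|\le Cw^d,\qquad\|\mathbf E\xi_Q^\pm\|\le C,\qquad\mathbf E\|\xi_Q^\pm\|^2\le Cw^d.$$

Fix $\varepsilon>0$ and put
$$\zeta_Q=-t\cdot\xi_Q^\sigma+\|t\|\sum_\pm\|\xi_Q^\pm\|\,\mathbf 1\{\|\xi_Q^\pm\|>\varepsilon w^d\}.$$
Then $|\zeta_Q|\le C$ and $|\mathbf E\zeta_Q|+\mathbf E\zeta_Q^2\le C_\varepsilon w^{-d}$. Hence $\mathbf Ee^{\lambda\zeta_Q}\le1+C_{\varepsilon,\lambda}w^{-d}$ for every $\lambda>0$. Split the blocks into $2^d$ classes by parity. Within a class, Lemma 5 bounds the expectation of a product by $1+o(1)$ times the product of the expectations. Hölder's inequality over the classes gives
$$\mathbf E\exp\Big(\lambda\sum_Q\zeta_Q\Big)=O(1)\quad\text{for every }\lambda>0.\tag{5}$$

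Call $Q$ *irregular* if $Q^{+w}$ meets $\partial\widehat\gamma$ for some large finite cluster $\gamma$, and *regular* otherwise. A connected set of $k\ge\ell$ cells meets at most $C(1+k/w)\le Ck/\ell$ of the sets $Q^{+w}$. So there are at most $CN_n/\ell$ irregular blocks.

Let $Q$ be regular. By (T), the large clusters with a point in $Q^{+1}$ are either all infinite, or reduce to one finite cluster $\gamma$. In the first case, $\Phi=\Phi^{\sigma,\ell}$ on $Q^{+1}$. In the second, $Q\subset\widehat\gamma$, and $\Phi$ agrees on $Q^{+1}$ with one of $\Phi^{\pm,\ell}$. Let $D$ be the union of the blocks of the second kind.

We have
$$\mathbf E\mathbf T_Q(\Phi^\sigma)-\mathbf E\mathbf T_Q(\Phi^{-\sigma})=|Q\cap\Lambda|\,\delta+O(w^{d-1}).$$
Summing over the blocks, we find that on $\mathcal A$, for large $n$,
$$X\le\sum_Q\zeta_Q+\frac{CN_n}\ell+\big((t\cdot\delta)_++3\varepsilon\|t\|\big)|D|.\tag{6}$$

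Let $D^*$ be the union of the cells which meet $\widehat\gamma$ for some large finite cluster $\gamma$ with $\widehat\gamma\cap\Lambda^{+n}\ne\emptyset$. Then $D\subset D^*$, and the boundary of $D^*$ is covered by $\mathcal C_n$. Thus $\mathrm{Per}\,D^*\le CN_n$, and the isoperimetric inequality gives
$$|D|\le|D|^{1/d}|D^*|^{1-1/d}\le C|D|^{1/d}N_n.\tag{7}$$

If $d\ge3$, the last term of (6) is at most $Cn^{1-d/2}N_n=o(1)N_n$. By (5) and Lemma 6(ii), $\mathbf Ee^X=O(1)$ for every $u$. This proves (i). From now on $d=2$.

*Step 3. The set $K$ contains $\{u:u\cdot\delta\le\kappa\}$.*

We claim that
$$\mathbf E\,e^{\beta|D|/n}=O(1)\quad\text{for every }0<\beta<\tau\,\mathrm{ch}(W).\tag{8}$$
Suppose that (8) holds and that $u\cdot\delta<\kappa$. Take $\varepsilon$ small in (6), and apply Hölder's inequality with an exponent close to $1$ on the last term. By (5) and Lemma 6(ii), $\mathbf Ee^X=O(1)$. Since $K$ is closed, the assertion follows.

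To prove (8), choose $\varepsilon_0$ so small that, by (7), $\beta|D|/n\le N_n$ whenever $|D|\le\varepsilon_0n^2$. This event contributes $O(1)$. Since $|D|\le Cn^2$, the event $N_n>C_2n$ contributes $o(1)$ when $C_2$ is large.

Let $\mathcal B$ be the remaining event. On $\mathcal B$, for large $n$, the set $D^*/n$ belongs to the class $\mathcal K$ of subsets $A$ of a fixed ball with $\mathrm{Per}\,A\le CC_2$ and $|A\cap W|\ge\varepsilon_0/2$. This class is compact in $L^1$ [2]. We show that, for each $A\in\mathcal K$ and small $\varepsilon>0$, there is $\rho\in(0,\varepsilon)$ such that for large $n$
$$\mathbb P\big(\mathcal B,\ |(D^*/n)\triangle A|\le\rho\big)\le\exp\big(-n(\tau\,\mathrm{Per}\,A-C\varepsilon)\big),\tag{9}$$
where $C$ depends on neither $A$ nor $\varepsilon$.

De Giorgi's structure theorem and the Vitali-Besicovitch covering theorem [2] provide finitely many disjoint closed rectangles $R_i$ with two properties. Their bases have lengths $s_i$ with $\sum_is_i\ge\mathrm{Per}\,A-\varepsilon$. Inside $R_i$, the set $A$ differs from the half of $R_i$ adjacent to its base by an area at most $\varepsilon|R_i|$. Choose $\rho<\varepsilon\min(1,\min_i|R_i|)$.

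Cut each $nR_i$ into columns of width $w$, perpendicular to its base. Let $J$ be the $(w+1)$-neighbourhood of $\mathcal C_n$. On $\mathcal B$, we have $|J|\le Cw^2N_n/\ell=o(n^2)$.

Call a column *good* if it contains a point $x\in D^*\setminus J$ and a point $y\notin D^*\cup J$. In any other column, one half is contained in the union of $J$ and the set where $D^*$ differs from the lower half of $nR_i$. On the event in (9), this union occupies at most a fraction $3\varepsilon$ of $nR_i$. So at least a fraction $1-7\varepsilon$ of the columns of each $nR_i$ are good.

In a good column, the cross-section through $x$ lies inside some $\widehat\gamma$, and the cross-section through $y$ lies outside it. Neither meets $\partial\widehat\gamma$. Remove a strip of width $\ell$ along each long side of the column. In the rectangle that remains, $\partial\widehat\gamma$ separates the two cross-sections, so it contains a continuum joining the long sides. This continuum is vacant and has diameter at least $w-2\ell$.

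For a given column, such a continuum exists with probability at most
$$Cn^2a(w-2\ell)\le e^{-(\tau-\varepsilon)w}.$$
The trimmed columns are convex and at mutual distances at least $2\ell$. By Lemma 5, these probabilities multiply up to a factor $1+o(1)$. There are only $2^{O(\sqrt n)}$ possible sets of good columns, and (9) follows.

On the event in (9), $|D|\le n^2(|A\cap W|+2\varepsilon)$. Since $W$ is convex,
$$\mathrm{Per}\,A\ge\mathrm{Per}(A\cap W)\ge\mathrm{ch}(W)\,|A\cap W|.$$
The contribution of this event to (8) is therefore at most
$$\exp\Big(-n\big[(\tau\,\mathrm{ch}(W)-\beta)\varepsilon_0/2-C\varepsilon\big]\Big),$$
which tends to $0$ for small $\varepsilon$. Finitely many such neighbourhoods cover $\mathcal K$, so (8) is proved.

*Step 4. Construction of a droplet.*

Let $u\cdot\delta>\kappa$. Choose a convex set $Y\subset W$ with smooth boundary such that
$$|W|^{-1/2}\,|Y|\;u\cdot\delta>\tau\,\mathrm{Per}\,Y.\tag{10}$$
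For small $\varepsilon>0$ and $0\le i\le4$, let $Y_i$ be the image of $nY$ under the homothety of ratio $1-i\varepsilon$ about one of its interior points. The constants below do not depend on $\varepsilon$.

We first build a vacant circuit along $\partial Y_3$. Choose a large $L$ with $a(L)\ge e^{-(\tau+\varepsilon)L}$. For $\|x-y\|=L$, let $E(x,y)$ be the event that a vacant path joins $B(x,1)$ to $B(y,1)$ inside the lens $B(x,L+1)\cap B(y,L+1)$.

The vacant set is locally semi-algebraic, so its components are path connected. On the event defining $a(L)$, stop a vacant path from $B(0,1)$ when its diameter reaches $L$, and keep the part between two of its points at distance $L$. One of $O(L^3)$ fixed events $E(x,y)$ then occurs. By isometry invariance,
$$\mathbb P(E(x,y))\ge cL^{-3}e^{-(\tau+\varepsilon)L}.$$

Place $k\le n\,\mathrm{Per}\,Y/L$ chords $[x_j,y_j]$ of length $L$ around $\partial Y_3$, separated by gaps of length $\sqrt L+o(1)$. For large $n$, the $1$-neighbourhoods of the lenses are at mutual distances greater than $\sqrt L/2$. By Lemma 5, all the events $E(x_j,y_j)$ occur with probability at least $(\mathbb P(E(x,y))/2)^k$.

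These events are preserved when points are deleted. By (3), we may also require the $2$-neighbourhoods of the gaps to be empty, at the price of a factor $e^{-Ck\sqrt L}$. Call the resulting event $E_1$. On $E_1$, the paths join into a closed vacant curve which winds around $Y_4^{+1}$ and stays within distance $CL$ of $\partial Y_3$. For $L$ large,
$$\mathbb P(E_1)\ge\exp\big(-n(\tau+2\varepsilon)\,\mathrm{Per}\,Y\big).$$

Let $E_2$ be the event that no large vacant continuum meets $Y_4^{+1}$ and that
$$\big\|\mathbf T_{Y_4}(\Phi^{-\sigma,\ell})-|Y_4|\,m^{-\sigma}\big\|\le\varepsilon n^2.$$
It depends on the points and coins in $Y_4^{+\ell+3}$. Its probability tends to $1$ by (4) and Lemma 6. By Lemma 5, $\mathbb P(E_1\cap E_2)\ge\mathbb P(E_1)/2$.

On $E_1\cap E_2$, every cluster with a point in $Y_4^{+1}$ is enclosed by the curve. By (T), at most one of them is large. Its coin plays no part in $E_1\cap E_2$, and one of its two values makes $\Phi=\Phi^{-\sigma,\ell}$ on $Y_4^{+1}$. We obtain an event $E$, depending only on the points and coins in $Y_2$, such that
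$$\mathbb P(E)\ge\tfrac14\mathbb P(E_1),\qquad\big\|\mathbf T_{Y_4}(\Phi)-|Y_4|\,m^{-\sigma}\big\|\le\varepsilon n^2\ \text{ on }E.$$

*Step 5. The droplet keeps its probability given the observed boundary.*

Let $\mathcal H$ be generated by the points and coins outside $Y_1$. Let $F_0\in\mathcal H$ be the event that every cluster of $\eta\setminus Y_1$ having a point outside $Y_0$ and a point in $Y_1^{+1}$ is infinite. On $F_0$, the configuration $\Phi\setminus Y_0$ is determined by $\mathcal H$.

If $F_0$ fails, consider the outer boundary of an offending cluster. If it avoids $Y_1^{+1}$, it is a large vacant continuum for $\eta$ which surrounds a point of $\Lambda$. Otherwise, it contains a vacant continuum crossing from $\partial Y_1^{+1}$ to $\partial Y_0$. In both cases $\mathcal C_n\ne\emptyset$. Hence $\mathbb P(F_0)\to1$.

Let $F_1\in\mathcal H$ be the intersection of $F_0$ with the event
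$$\big\|\mathbf T_{(Y_0^{+1})^c}(\Phi)-n^2|W\setminus Y|\,m^\sigma\big\|\le\varepsilon n^2 .$$
By (4), $\mathbb P(F_1)\to1$. Since $Y_0\subset\Lambda$, we have $F\cap F_1\in\mathcal H$ for every $F\in\mathcal F_n$. Lemma 5 gives $\mathbb P(E\cap F_1\cap F)\ge\frac12\mathbb P(E)\,\mathbb P(F_1\cap F)$, that is,
$$\mathbb P(E\cap F_1|\mathcal F_n)\ge\tfrac12\mathbb P(E)\,\mathbb P(F_1|\mathcal F_n).$$
The right side is at least $\mathbb P(E)/4$ with probability tending to $1$.

By Poisson domination, the layer $Y_0^{+1}\setminus Y_4$ contains more than $C\varepsilon n^2$ points with probability at most $e^{-\varepsilon n^2}$. By Markov's inequality, the conditional probability of this event given $\mathcal F_n$ is at most $e^{-\varepsilon n^2/2}$, with probability tending to $1$. Outside this event and on $E\cap F_1$,
$$\big\|\mathbf T(\Phi)-|\Lambda|\,m^\sigma+n^2|Y|\,\delta\big\|\le C\varepsilon n^2.$$

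Finally, $|\Lambda|^{-1}\mathbf E(\mathbf T(\Phi)|\mathcal F_n)\to m^\sigma$ in probability. So, with probability tending to $1$, for all $v$ in a fixed bounded neighbourhood of $u$,
$$\psi_n(v)\ge n\big(|W|^{-1/2}\,|Y|\;v\cdot\delta-\tau\,\mathrm{Per}\,Y-C\varepsilon\big).$$
Take $\varepsilon$ small. By (10) and criterion (b), $K$ almost surely avoids a neighbourhood of $u$.

*Conclusion step.*

Steps 3 to 5 show that $K=\{u:u\cdot\delta\le\kappa\}$ along every subsequence. Theorem 2 and the formula for the projection onto a half-plane give (ii).

For (iii), (3) and Lemma 6(i) show that the origin lies in $U(\Phi^-)$, or outside $U(\Phi^+)$, with probability at most $Ce^{-cz}$. The second coordinate of $\delta$ therefore satisfies $|\delta_2|\to1$ as $z\to\infty$.

The coverage indicators are bounded, so the proof of (4) applies to them with constants independent of $z\ge z_0$. Their covariance at distance $r$ is thus at most $C\min(e^{-cz},e^{-cr})$. Integrating over the plane gives $\mathcal I_{22}\le Cz^2e^{-cz}$. Hence
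$$s^2\ge\frac{\delta_2^2}{\mathcal I_{22}}\ge c\,z^{-2}e^{cz}.$$
Since $\kappa\le Cz$, we have $\kappa/s\to0$. The mass $\mathbb P(N>\kappa/s)$ of the atom tends to $1/2$. ∎
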